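\documentclass[12pt,twoside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customtheorem}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{innercustomcor}{Corollary}
\newenvironment{customcorollary}[1]
  {\renewcommand\theinnercustomcor{#1}\innercustomcor}{\endinnercustomcor}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\G}{\Gamma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Aut}{\operatorname{Aut}}
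\newcommand{\Out}{\operatorname{Out}}
\newcommand{\dd}{\partial}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\co}{\colon\thinspace}

\begin{document}

\title[A congruence subgroup property for Schottky subgroups]{A congruence subgroup property for Schottky subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that suitable powers of any finite set of independent pseudo-Anosov mapping classes, on a hyperbolic surface of finite type and arbitrary genus, generate a subgroup which has the congruence subgroup property and is closed in the congruence topology. The main step is to show that, for a closed surface, the associated hyperbolic surface-by-free group is virtually compact special.
\bigskip

\noindent {\bf AMS Math Classification:} 57K20, 20F65, 20F67, 20E26.
\end{abstract}

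\maketitle

\section{Introduction}
\subsection{The congruence subgroup property}
Throughout, $S$ is a connected oriented surface of finite type without boundary, with $\chi(S)<0$, and $\G(S)$ is its mapping class group. The \emph{congruence topology} on $\G(S)$ is defined by the kernels of the representations $\G(S)\to\Out(\pi_1(S)/K)$, where $K$ runs over the characteristic subgroups of finite index. A finitely generated subgroup $H\leq\G(S)$ has the \emph{congruence subgroup property} if this topology induces on $H$ its full profinite topology, that is, if the natural homomorphism
\[
\wh H\longrightarrow\Out\bigl(\wh\pi_1(S)\bigr)
\]
is injective. A companion question is whether $H$ is closed in the congruence topology. If so, $H$ is in particular \emph{separable}: it is an intersection of subgroups of finite index.

For $H=\G(S)$, the first question is a problem of Ivanov~\cite{Ivanov}. It is solved in genus at most $2$ (cf.\ \cite{DDH,Asada,hyp,CongTop}) and open beyond (cf.\ \cite[Question~9.6]{DGS}). Boggi~\cite{Sym} established the property for the centralizer of a finite subgroup $G$, provided that $S/G$ has genus at most $2$. Leininger and McReynolds~\cite{LM} proved separability for solvable, geometric and handlebody subgroups.

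Much less is known about subgroups which preserve no such structure. The basic examples come from ping-pong. Pseudo-Anosov classes are \emph{independent} if no two of them have a common nonzero power. On a closed surface, high powers of independent pseudo-Anosov classes freely generate a \emph{Schottky subgroup}, that is, a free convex cocompact subgroup (cf.\ \cite{Mosher} and \cite[Theorem~1.4]{FM}). Reid~\cite{Reid} asked whether convex cocompact subgroups are separable. Under the hypothesis that all hyperbolic groups are residually finite, both his question and Ivanov's have positive answers \cite{BHMS,Wilton}. Unconditionally, Hagen and Sisto~\cite{HS} found separable examples among certain specially constructed free subgroups.

Our main result answers both questions for the ping-pong groups, with no assumption on the genus or on the pseudo-Anosov classes.

\begin{customtheorem}{A}
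Let $\phi_1,\ldots,\phi_k\in\G(S)$, with $k\geq2$, be independent pseudo-Anosov classes. There is an integer $N\geq1$ such that, for all positive multiples $n_1,\ldots,n_k$ of $N$, the group $H=\langle\phi_1^{n_1},\ldots,\phi_k^{n_k}\rangle$ is free of rank $k$ and satisfies:
\begin{enumerate}
\item $H$ has the congruence subgroup property;
\item $H$ is closed in the congruence topology, and hence separable in $\G(S)$.
\end{enumerate}
\end{customtheorem}

\begin{customcorollary}{B}
The closure of $H$ in $\Out(\wh\pi_1(S))$ is a free profinite group of rank $k$. Every finitely generated subgroup of $H$ has the congruence subgroup property, and every product $H_1\cdots H_r$ of finitely generated subgroups of $H$ is closed in the congruence topology of $\G(S)$.
\end{customcorollary}

We do not settle Ivanov's problem itself, nor Reid's question for all convex cocompact subgroups. Passing to powers is essential in our proof.

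\subsection{Surface-by-free groups}
Let now $S$ be closed. The inverse image $E_H$ in $\Aut(\pi_1(S))$ of a subgroup $H\leq\G(S)$ fits in the exact sequence
\begin{equation}\label{extension}
1\to\pi_1(S)\to E_H\xrightarrow{\ q\ }H\to1.
\end{equation}
For $H$ as in Theorem~A, these are the hyperbolic surface-by-free groups discovered by Mosher~\cite{Mosher}. Theorem~A is a consequence of the following result.

\begin{customtheorem}{C}
Let $S$ be closed and let $\phi_1,\ldots,\phi_k\in\G(S)$ be independent pseudo-Anosov classes. There is an integer $N\geq1$ such that, for all positive multiples $n_1,\ldots,n_k$ of $N$, the group $H=\langle\phi_1^{n_1},\ldots,\phi_k^{n_k}\rangle$ is a Schottky subgroup of rank $k$ and $E_H$ is virtually compact special.
\end{customtheorem}

In particular, $E_H$ is linear over $\Z$ and its quasiconvex subgroups are separable~\cite{HW}. For $k=1$, this is the fibered case of the theorem of Agol and Wise \cite{Agol,Wise}. For $k\geq2$, the group $E_H$ is an amalgam of hyperbolic $3$-manifold groups along a common fiber subgroup. This subgroup is not quasiconvex, so the combination theorems of \cite{Wise} do not apply. Mj~\cite{Mj} cubulated $E_H$ when $H$ preserves a tight tree in the curve complex satisfying additional conditions, and these are the groups used in~\cite{HS}.

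Theorem~C also gives invariant classes in the cohomology of finite covers. This is the opposite of the behaviour conjectured by Putman and Wieland~\cite{PW} for the whole mapping class group.

\begin{customcorollary}{D}
Let $H$ be as in Theorem~C. For every $r$, there is a finite cover $S'\to S$ such that a finite index subgroup of $H$ lifts to a subgroup of $\G(S')$ which acts trivially on a subgroup of rank $r$ of $H^1(S',\Z)$.
\end{customcorollary}

To prove Theorem~C, we construct a single quasiconvex subgroup of codimension one in $E_H$. For each $i$, we cut a finite cover of $S$ along a lift of a fixed curve $c$ and a lift of $\phi_i^{n_i}(c)$, and we join the resulting surfaces along copies of $c$. In a fibered $3$-manifold, constructions of this kind go back to Cooper, Long and Reid~\cite{CLR} and to Masters~\cite{Masters}. Here $2k$ sheets meet along each copy of $c$, and the new point is to make any two of them diverge. We choose the covers so that, seen from $c$, the limit set of each sheet is concentrated near the endpoints of one of the $2k$ invariant laminations. The Cannon--Thurston map keeps these sets apart.

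\section{Preliminary results}
Until Section~\ref{punctures}, the surface $S$ is closed. We fix a hyperbolic metric on it, so that $\Pi=\pi_1(S)$ acts on the hyperbolic plane $\HH$ and on its circle at infinity $\bS$.

\subsection{Laminations and the Cannon--Thurston map}
The action of $\Pi$ on $\bS$ extends to an action of $E_{\G(S)}$ by orientation-preserving homeomorphisms. We let $E_{\G(S)}$ act on geodesics, on half-planes and on convex hulls of closed subsets of $\bS$ through their ideal points. This action is not isometric, but it preserves crossing of geodesics and inclusion of half-planes.

By a \emph{lamination} we mean the preimage in $\HH$ of a minimal filling geodesic lamination of $S$. We use the following standard facts (cf.\ \cite{CB}). A lamination $\Lambda$ has uncountably many leaves, at most two leaves share a given endpoint, and every half-leaf projects to a dense subset of $\Lambda/\Pi$. The complementary regions are ideal polygons, which we call the \emph{polygons of $\Lambda$}, and they form finitely many $\Pi$-orbits. Let $\dd\Lambda\subset\bS$ be the set of endpoints of leaves. Asymptotic rays have the same accumulation set in $S$. Hence $\dd\Lambda$ contains no endpoint of an axis of $\Pi$, and $\dd\Lambda\cap\dd\Lambda'=\emptyset$ for $\Lambda\neq\Lambda'$.

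A pseudo-Anosov class has an attracting and a repelling lamination. Those of $k$ independent classes are $2k$ distinct laminations. By \cite[Chapter~5]{CB}, every pseudo-Anosov class has a power $\phi$ such that $\phi$ and $\phi^{-1}$ both have the following property.
\begin{itemize}
\item[(R)] Let $I\subset\bS$ be the open arc cut off by a side of a polygon of the attracting lamination, away from the polygon. Then there is $t\in q^{-1}(\phi)$ which fixes the endpoints of $I$ and exactly one point of $I$. This point is repelling for $t$, and it is an endpoint of a leaf of the repelling lamination.
\end{itemize}

We collect what we need about Schottky subgroups.

\begin{theorem}\label{known}
Let $H\leq\G(S)$ be a nontrivial Schottky subgroup.
\begin{enumerate}
\item The group $E_H$ is hyperbolic, the nontrivial elements of $H$ are pseudo-Anosov, and the finitely generated subgroups of $H$ are Schottky \cite{FM}.
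\item Every finitely generated subgroup of infinite index of $\Pi$ is quasiconvex in $E_H$ \cite{DKL,MR}.
\item The inclusion $\Pi\hookrightarrow E_H$ extends continuously to an $E_H$-equivariant map $\kappa\co\bS\to\dd E_H$ \cite{CT,Mitra98}. Two distinct points have the same image if and only if they are the endpoints of a leaf, or two vertices of a polygon, of the ending lamination attached to some point of $\dd H$ \cite{Mitra97,MR}. These laminations are minimal and filling, and they include the attracting lamination of every nontrivial element of $H$.
\end{enumerate}
\end{theorem}

From (iii) and the remarks above we get, for every lamination $\Lambda$,
\begin{equation}\label{saturated}
\kappa^{-1}\bigl(\kappa(\dd\Lambda)\bigr)=\dd\Lambda.
\end{equation}

\subsection{Subgroups of codimension one}
Let $W$ be a subgroup of a group $G$ with a finite generating set $\Sigma$. A subset of $G$ is \emph{$W$-finite} if it lies in finitely many cosets $Wg$. We say that $W$ has \emph{codimension one} if there is a left $W$-invariant function $F\co G\to\Z/2$ such that neither fiber of $F$ is $W$-finite, while $\{g\mid F(gu)\neq F(g)\}$ is $W$-finite for every $u\in\Sigma$.

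Suppose that $G$ is hyperbolic and that $W$ is quasiconvex of codimension one. Then Sageev's construction gives a cocompact action of $G$ with unbounded orbits on a CAT(0) cube complex, in which every hyperplane stabilizer contains a conjugate of $W$ with finite index \cite{Sageev95,Sageev97,GMRS}. We combine this with a theorem of Groves and Manning, which builds on \cite{Agol,Wise}.

\begin{theorem}[{\cite[Theorems~A and~D]{GM}}]\label{GM}
Let a hyperbolic group $G$ act cocompactly on a CAT(0) cube complex. If the hyperplane stabilizers are quasiconvex, then so are all cell stabilizers. If the cell stabilizers are quasiconvex and virtually compact special, then $G$ is virtually compact special.
\end{theorem}

The next statement is an immersed version of the reduction theorem of Manning, Mj and Sageev in the appendix to~\cite{Mj}.

\begin{proposition}\label{criterion}
Let $H\leq\G(S)$ be a nontrivial Schottky subgroup. If $E_H$ has a quasiconvex subgroup of codimension one, then $E_H$ is virtually compact special.
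\end{proposition}
\begin{proof}
The cell stabilizers in Sageev's complex are quasiconvex by Theorem~\ref{GM}, and they have infinite index because the orbits are unbounded. By the same theorem, it is enough to show that every quasiconvex subgroup $K\leq E_H$ of infinite index is virtually compact special.

The limit set of such a $K$ is a proper subset of $\dd E_H$, while the limit set of the infinite normal subgroup $\Pi$ is all of $\dd E_H$. So $K\cap\Pi$ has infinite index in $\Pi$.

Let $Y$ be a finite $2$-complex with fundamental group $K$. Realize $q|_K$ by a piecewise linear map from $Y$ to a rose with fundamental group $H$, and let $\tau\subset Y$ be the preimage of a set consisting of one generic point in each petal. The group $K$ acts cocompactly on the tree dual to the preimage of $\tau$ in the universal cover of $Y$. Up to conjugacy, the stabilizers are the images of the fundamental groups of the components of $\tau$ and of $Y\ssm\tau$. They are therefore finitely generated and contained in $K\cap\Pi$. Hence they are free and, by Theorem~\ref{known}(ii), quasiconvex in $E_H$ and so in $K$. Theorem~\ref{GM}, applied to this tree, concludes the proof.
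\end{proof}

\subsection{Broken geodesics}
We write $(x\cdot y)_w$ for the Gromov product, and we choose hyperbolicity constants $\delta$ so that $(x\cdot z)_w\geq\min\{(x\cdot y)_w,(y\cdot z)_w\}-\delta$. We recall a standard estimate.

\begin{lemma}\label{broken}
Let $\beta\geq0$ and $L>2\beta+3\delta$. Let $x_0,\ldots,x_{m+1}$ be points of a $\delta$-hyperbolic space such that $d(x_{j-1},x_j)\geq L$ and $(x_{j-1}\cdot x_{j+1})_{x_j}\leq\beta$ for $1\leq j\leq m$. Then, for $1\leq j\leq m$,
\[
(x_0\cdot x_{j-1})_{x_j}\geq L-\beta-\delta
\qquad\mbox{and}\qquad
(x_0\cdot x_{m+1})_{x_j}\leq\beta+2\delta.
\]
\end{lemma}
\begin{proof}
The first inequality is clear for $j=1$. If it holds for $j$, hyperbolicity gives $(x_0\cdot x_{j+1})_{x_j}\leq\beta+\delta$. For $j<m$, the identity
$(x_0\cdot x_j)_{x_{j+1}}=d(x_j,x_{j+1})-(x_0\cdot x_{j+1})_{x_j}$
then gives the first inequality for $j+1$. We have also obtained the second inequality for $j=m$. For $j<m$, the same induction from the other end gives $(x_{m+1}\cdot x_{j+1})_{x_j}\geq L-\beta-\delta>\beta+2\delta$. Together with $(x_0\cdot x_{j+1})_{x_j}\leq\beta+\delta$, this implies the second inequality.
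\end{proof}

\section{Proof of Theorem~C}
After replacing the $\phi_i$ by a common power, we may assume that they freely generate a Schottky subgroup $H_0$ and that they and their inverses satisfy~(R). It is enough to find $N$ such that the conclusion of Theorem~C holds whenever all $n_i\geq N$.

Put $E_0=E_{H_0}$. Distances, Gromov products, the constant $\delta$ and the map $\kappa$ all refer to this group, which does not depend on the $n_i$. We write $\ol{E}_0=E_0\cup\dd E_0$. A \emph{direction} is an element $e\in\{\pm1,\ldots,\pm k\}$. We put $\phi_{-i}=\phi_i^{-1}$ and $n_{-i}=n_i$, and we let $\Lambda_e$ be the attracting lamination of $\phi_e$.

\subsection{Lines and arcs}\label{arcs}
Fix $c\in\Pi$ representing an essential simple closed curve. Let $\ell$ be its axis and put $C=\langle c\rangle$. A pseudo-Anosov class preserves no curve, so the stabilizer of $\ell$ in $E_0$ is $C$. A \emph{line} is a geodesic $\lambda=g\ell$ with $g\in E_0$. It determines a coset $A(\lambda)=gC$ and a \emph{level} $q(g)\in H_0$. The lines of level $h$ are the lifts of the simple closed geodesic $h(c)$.

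The cosets $A(\lambda)$ are uniform quasigeodesics in $E_0$, with endpoints $\kappa(\dd\lambda)$. We will use the following consequence.
\begin{itemize}
\item[($*$)] If the endpoints of lines $\lambda_m$ converge to $\xi$ and $\xi'$ with $\kappa(\xi)=\kappa(\xi')$, then every neighbourhood of $\kappa(\xi)$ in $\ol{E}_0$ contains $A(\lambda_m)$ for large $m$.
\end{itemize}

The group $C$ acts properly and cocompactly on $\Omega=\bS\ssm\dd\ell$. We measure lengths in $\Omega$ with a $C$-invariant Riemannian metric. Consider a polygon of $\Lambda_e$ which meets $\ell$, and a side of it which does not. We call the open arc cut off by this side, away from the polygon, an \emph{$e$-arc}. Its closure is contained in $\Omega$. Let $\Xi_e$ be the complement in $\Omega$ of the union of the $e$-arcs. It is closed in $\Omega$ and $C$-invariant.

\begin{lemma}\label{earcs}
The $e$-arcs are pairwise disjoint, and $\Xi_e\subset\dd\Lambda_e$. In particular, the union of the $e$-arcs is dense in $\Omega$.
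\end{lemma}
\begin{proof}
The $e$-arcs of a single polygon are disjoint. If $\Delta$ and $\Delta'$ are distinct polygons meeting $\ell$, then $\Delta'$ and its $e$-arcs lie behind a side of $\Delta$ which crosses $\ell$. This proves disjointness.

Let $\xi\in\Omega\ssm\dd\Lambda_e$. The leaves crossing $\ell$ form a nonempty closed $C$-invariant family, ordered along $\ell$. Each of them has $\xi$ either on its forward or on its backward side. Both cases occur, since $\xi\notin\dd\ell$, and both conditions are closed, since $\xi\notin\dd\Lambda_e$. So $\xi$ lies between two consecutive leaves of the family. These are the two sides crossing $\ell$ of some polygon, and $\xi$ lies in the arc cut off by another side of this polygon. Hence $\xi\notin\Xi_e$.

The last assertion holds because the endpoints of axes of $\Pi$ are dense in $\bS$ and do not belong to $\dd\Lambda_e$.
\end{proof}

We also fix a primitive element $b\in\Pi$ which does not represent a simple curve and whose axis $\alpha$ crosses $\ell$. Then $\alpha$ is not a line. The lines of level $1$ which cross $\alpha$ form finitely many $\langle b\rangle$-orbits. Choose representatives $\gamma_r\ell$, with $\gamma_r\in\Pi$ and $\gamma_1=1$, and let $B=\bigcup_r\langle b\rangle\gamma_r$. The closure of $B$ in $\ol{E}_0$ is $\ol B=B\cup\{b^{\pm\infty}\}$.

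Choose a compact set $\Xi_e^0\subset\Xi_e$ with $C\Xi_e^0=\Xi_e$, and put $Z_e=\kappa(\Xi_e^0)$. By Lemma~\ref{earcs} and~\eqref{saturated}, the sets $CZ_e=\kappa(\Xi_e)$ are pairwise disjoint and contain none of the points $c^{\pm\infty}$, $b^{\pm\infty}$. The group $C$ acts properly on $\ol{E}_0\ssm\{c^{\pm\infty}\}$. So we can choose compact neighbourhoods $V_e$ of $Z_e$ in this space such that:
\begin{itemize}
\item[(N1)] the sets $CV_e$ are pairwise disjoint and do not meet $\ol B$.
\end{itemize}
In particular, they do not meet $C$. The closure of $CV_e$ in $\ol{E}_0$ is $CV_e\cup\{c^{\pm\infty}\}$. Gromov products between disjoint compact subsets of $\ol{E}_0$ are bounded, so there is $\beta\geq0$ such that:
\begin{itemize}
\item[(N2)] $(x\cdot y)_1\leq\beta$ for all $x,y\in E_0$ with $x\in V_e$ and $y\in C\cup\bigcup_{e'\neq e}CV_{e'}$.
\end{itemize}
Finally, by compactness of $Z_e$, we can choose $L>2\beta+3\delta$ and neighbourhoods $U_e\subset V_e$ of $Z_e$ such that:
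\begin{itemize}
\item[(N3)] if $x\in U_e\cap E_0$, then $d(1,x)\geq L$, and every $y\in E_0$ with $(x\cdot y)_1\geq L-\beta-\delta$ lies in $V_e$.
\end{itemize}

\subsection{Finite covers}
A \emph{complementary region} of a family of disjoint geodesics is the closure of a component of the complement of their union. The following proposition is the heart of the proof.

\begin{proposition}\label{covers}
There is $N$ such that, if all $n_i\geq N$, then for $1\leq i\leq k$ there are an element $s_i\in q^{-1}(\phi_i^{n_i})$ and a subgroup $\Pi_i\leq\Pi$ of finite index, containing $c$ and $s_ics_i^{-1}$, with the following properties.
\begin{enumerate}
\item The lines of the family $\cF_i=\Pi_i\ell\cup\Pi_is_i\ell$ are pairwise disjoint.
\item Put $\cF_{-i}=s_i^{-1}\cF_i$. Let $e$ be a direction and let $R$ be one of the two complementary regions of $\cF_e$ adjacent to $\ell$. Then $R$ has a boundary line of level $\phi_e^{n_e}$. Moreover, for every boundary line $\lambda\neq\ell$ of $R$, there is $a\in\Z$ with $A(\lambda)\subset c^aU_e$.
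\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: selecting arcs.}
By ($*$) and the compactness of $\Xi_e^0$, there is $\varepsilon>0$ with the following property. If both endpoints of a line $\lambda$ lie within distance $\varepsilon$ of a point of $\Xi_e$, then $A(\lambda)\subset c^aU_e$ for some $a$.

By Lemma~\ref{earcs}, for each $e$ we can select finitely many $C$-orbits of $e$-arcs such that the components of the complement of their union in $\Omega$ have length less than $\varepsilon/3$. We call these components, which may be single points, the \emph{$e$-gaps}. Their endpoints lie in $\Xi_e$. Fix a representative $I$ of each selected orbit. Let $t_I\in q^{-1}(\phi_e)$ be the element given by~(R), and let $x_I\in I$ be its repelling fixed point.

\smallskip
\emph{Step 2: pairing arcs.}
Let $I$ be one of these representatives, of direction $e$. The point $x_I$ is an endpoint of a leaf $\mu$ of $\Lambda_{-e}$. Choose a leaf $\nu_I$ of $\Lambda_{-e}$ which crosses $\ell$ and has no vertex of a polygon as an endpoint. Its endpoints then lie outside the closed subset of $\Omega$ formed by the closures of the selected $(-e)$-arcs. There are uncountably many choices for $\nu_I$. So we may assume that, for distinct $I$, the endpoints of the $\nu_I$ lie in distinct $C$-orbits.

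Half-leaves are dense. Hence there are points $p_m\in\mu$ tending to $x_I$, and elements $h_m\in\Pi$, such that $h_m^{-1}p_m$ tends to $\nu_I\cap\ell$. The leaves $h_m^{-1}\mu$ then converge to $\nu_I$. For a point $z\in\HH$, we have $h_mz\to x_I$. After passing to a subsequence, $h_m^{-1}z$ tends to an endpoint $\xi_I$ of $\nu_I$. It follows that the closed arc $h_m^{-1}(\bS\ssm I)$ shrinks to $\xi_I$, and that both endpoints of $h_m\ell$ tend to $x_I$. For large $m$ the line $h_m\ell$ crosses $\mu$, so its endpoints lie in $I$ on opposite sides of $x_I$.

Take $h_I=h_m$ with $m$ large, and put $I^*=h_I^{-1}(\bS\ssm\ol I)$ and $(I^*)^*=I$. Let $\cJ_e$ be the finite set consisting of the representatives of the selected $e$-arcs and of the arcs $I^*$, where $I$ runs over the representatives of the selected $(-e)$-arcs. If the indices $m$ are large enough, then the arcs $c^aJ$, for $a\in\Z$ and $J\in\cJ_e$, are pairwise disjoint and have closures in $\Omega$.

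None of these choices depends on the exponents $n_i$. Now put
\[
g_I=t_I^{n_e}h_I\qquad\mbox{and}\qquad g_{I^*}=g_I^{-1}.
\]
Since $t_I$ preserves $I$, we have, for every $J\in\cJ_e$,
\begin{equation}\label{pairing}
q(g_J)=\phi_e^{n_e}\qquad\mbox{and}\qquad g_J\bigl(\bS\ssm\ol{J^*}\bigr)=J.
\end{equation}

The endpoints of $g_I\ell$ bound a subarc $I'$ of $I$. By~(R), they converge to the two endpoints of $I$ as $n_e\to\infty$. By Theorem~\ref{known}(iii), the endpoints of $I$ have the same image under $\kappa$, and this image lies in $CZ_e$. Using ($*$), we choose $N$ so that the following holds for all representatives $I$ whenever all $n_i\geq N$:
\begin{itemize}
\item[(a)] both components of $I\ssm I'$ have length less than $\varepsilon/3$;
\item[(b)] $A(g_I\ell)\subset c^aU_e$ for some $a\in\Z$.
\end{itemize}

\smallskip
\emph{Step 3: the cover.}
Fix $i$, and let $e$ range over $\{i,-i\}$. Let $T_e$ be the convex hull of the complement in $\bS$ of the arcs $c^aJ$, for $a\in\Z$ and $J\in\cJ_e$. It is $C$-invariant, it has one side for each of these arcs, and it contains $\ell$ in its interior.

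Define a graph $\cT$ as follows. Its vertices of type $i$ are the cosets $gC$ with $q(g)=1$, and its vertices of type $-i$ are the cosets $gC$ with $q(g)=\phi_i^{n_i}$. A vertex $gC$ of type $e$ is joined to $gc^ag_JC$ for all $a\in\Z$ and $J\in\cJ_e$. This relation is symmetric because $g_{J^*}=g_J^{-1}$. The group $\Pi$ acts on $\cT$, transitively on the vertices of each type, with cyclic vertex stabilizers and finitely many orbits of edges.

Let $\cT_0$ be the component of the vertex $C$, and let $P\leq\Pi$ be its stabilizer. Then $P$ is finitely generated and acts transitively on the vertices of $\cT_0$ of each type. Put $s_i=g_J$ for some $J\in\cJ_i$. Then $s_iC\in\cT_0$, so $P$ contains $c$ and $s_ics_i^{-1}$.

To a vertex $gC$ of type $e$ we attach the \emph{tile} $gT_e$, which contains the line $g\ell$ in its interior. By~\eqref{pairing}, the tile of the neighbour $gc^ag_JC$ lies in the half-plane cut off by the side of $gT_e$ corresponding to $gc^aJ$, and the two tiles share that side. Distinct neighbours correspond to distinct sides. Along a path without backtracking, these half-planes are therefore nested. So the tiles of distinct vertices of $\cT_0$ have disjoint interiors. In particular, the lines of $P\ell\cup Ps_i\ell$ are pairwise disjoint, and they project to two disjoint simple closed geodesics in $\HH/P$.

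For each edge of $\cT_0$, draw the common perpendicular of the two corresponding lines. It lies in the union of the two tiles, which is convex. So its interior meets no line of $P\ell\cup Ps_i\ell$. These segments form finitely many $P$-orbits. Together with the two closed geodesics, their images form a compact subset of $\HH/P$. By Scott's theorem~\cite{Scott}, there is a subgroup $\Pi_i\geq P$ of finite index in $\Pi$ such that this compact set embeds in $\HH/\Pi_i$.

This proves (i). Moreover, no line of $\cF_i$ meets the interior of one of the perpendiculars. Apply this to the edges at the vertices $C$ and $s_iC$. We find that, for $e=\pm i$, $J\in\cJ_e$ and $a\in\Z$, the line $c^ag_J\ell$ is a boundary line of one of the two complementary regions of $\cF_e$ adjacent to $\ell$.

\smallskip
\emph{Step 4: proof of} (ii).
Let $\Omega_R$ be the component of $\Omega$ on the side of $R$. By Step~3, for every selected $e$-arc $c^aI\subset\Omega_R$, the line $c^ag_I\ell$ is a boundary line of $R$. These lines have level $\phi_e^{n_e}$, and they satisfy the required inclusion by~(b).

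Let $\lambda\neq\ell$ be any other boundary line of $R$. The arcs cut off by distinct boundary lines of $R$ are disjoint. So the arc cut off by $\lambda$ lies in a single component of the complement in $\Omega_R$ of the arcs $c^aI'$. By~(a), this component is an $e$-gap enlarged by less than $\varepsilon/3$ at each end. It therefore has length less than $\varepsilon$ and contains a point of $\Xi_e$. The choice of $\varepsilon$ gives $A(\lambda)\subset c^aU_e$ for some $a$.
\end{proof}

\subsection{A quasiconvex subgroup}
From now on, we fix $n_1,\ldots,n_k\geq N$ and put $H=\langle\phi_1^{n_1},\ldots,\phi_k^{n_k}\rangle$ and $E=E_H$. The group $H$ is a Schottky subgroup of rank $k$. The edges of its Cayley tree are the pairs $\{h,h\phi_e^{n_e}\}$. We only consider lines of the form $g\ell$ with $g\in E$.

A \emph{region} is a translate, by an element of $E$, of a complementary region of one of the families $\cF_i$. By Proposition~\ref{covers}(ii), the levels of the boundary lines of a region are the two endpoints of an edge of the Cayley tree. We say that the region \emph{lies over} this edge. A \emph{sided line} is a line together with one of its two sides. It is \emph{incident} to a region if the line is a boundary line of the region and the region lies on the chosen side.

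\begin{lemma}\label{regions}
\begin{enumerate}
\item A sided line of level $h$ is incident to exactly $2k$ regions, one over each edge $\{h,h\phi_e^{n_e}\}$. We call $e$ the \emph{direction} of that region at the line. For the line $\ell$, the region of direction $e$ is a complementary region of $\cF_e$.
\item The regions over a given edge form a locally finite family in $\HH$.
\item For a region $R$, let $A(R)$ be the union of the cosets $A(\lambda)$ over the boundary lines $\lambda$ of $R$. The sets $A(R)$ are uniformly quasiconvex in $E_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), we may assume that the line is $\ell$. Let $R$ be a complementary region of $\cF_i$, and suppose that $\ell$ is a boundary line of $gR$. Then $g^{-1}\ell\in\cF_i$, so $g^{-1}$ lies in $\Pi_iC=\Pi_i$ or in $\Pi_is_iC=\Pi_is_i$. Accordingly, $gR$ is a complementary region of $\cF_i$ or of $\cF_{-i}$. Conversely, each $\cF_e$ has exactly one complementary region adjacent to $\ell$ on each side, and it lies over $\{1,\phi_e^{n_e}\}$.

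A complementary region of $\cF_i$ is the universal cover of a component of the surface $\HH/\Pi_i$ cut along two closed geodesics. Hence there are finitely many $E$-orbits of regions, and each region $R$ is the convex hull of the limit set of its stabilizer $P_R$ in $\Pi$. This stabilizer is finitely generated, has infinite index in $\Pi$ and acts cocompactly on $R$. Since $\Pi$ is the stabilizer in $E$ of every edge of the Cayley tree, the regions over a given edge form finitely many $\Pi$-orbits. This gives~(ii).

The group $P_R$ has finitely many orbits of boundary lines and, by (i), contains the stabilizer of each of them. So $A(R)$ is a finite union of cosets $P_Rg$, and it is quasiconvex by Theorem~\ref{known}(ii). The constant is uniform because there are finitely many $E$-orbits of regions.
\end{proof}

Let $\cG$ be the bipartite incidence graph of sided lines and regions. The group $E$ acts on $\cG$, with two orbits of sided lines. Fix a side of $\ell$, let $\cW$ be the component of $\cG$ containing this sided line, and let $W\leq E$ be the stabilizer of $\cW$. Let $\cA$ be the union of the cosets $A(\lambda)$ over the lines $\lambda$ occurring in $\cW$.

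For a vertex $v$ of $\cG$, the set $\{g\in E\mid gv\in\cW\}$ is empty or a single coset $Wg$. Taking for $v$ the two sides of $\ell$, we see that $\cA$ is the union of $W$ and at most one other such coset.

\begin{lemma}\label{wall}
\begin{enumerate}
\item Each line occurs in $\cW$ with at most one of its sides.
\item If $\lambda\neq\ell$ occurs in $\cW$, then $A(\lambda)\subset\bigcup_eCV_e$.
\item The subgroup $W$ is quasiconvex in $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a path $\lambda_0,R_1,\lambda_1,\ldots,R_m,\lambda_m$ without backtracking in $\cG$, with $m\geq1$, where the sides of the lines are omitted from the notation. A region lies on only one side of each of its boundary lines, so $\lambda_{j-1}\neq\lambda_j$. Let $e_j$ be the direction of $R_j$ at $\lambda_j$. By Lemma~\ref{regions}(i) and Proposition~\ref{covers}(ii), for $1\leq j\leq m$ there is $x_j\in A(\lambda_j)$ such that
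\[
A(\lambda_{j-1})\subset x_jU_{e_j}.
\]
For $j<m$, the regions $R_j$ and $R_{j+1}$ are distinct and incident to the same sided line. So $R_{j+1}$ has a direction $e'\neq e_j$ at $\lambda_j$, and $A(\lambda_{j+1})\subset x_jCU_{e'}$.

Let $x_0\in A(\lambda_0)$ and $x_{m+1}\in A(\lambda_m)=x_mC$ be arbitrary. By (N2) and (N3), the points $x_0,\ldots,x_{m+1}$ satisfy the hypotheses of Lemma~\ref{broken}.

The first inequality of that lemma for $j=m$, together with (N3), gives $x_0\in x_mV_{e_m}$. Since $V_{e_m}$ does not meet $C$, we have $\lambda_0\neq\lambda_m$. This proves~(i). Taking $\lambda_m=\ell$, so that $x_m\in C$, we get~(ii).

By the second inequality, every $x_j$ lies within a uniformly bounded distance of a geodesic $[x_0,x_{m+1}]$. Choose a nearest point $p_j$ on this geodesic for $0\leq j\leq m+1$. The subsegments $[p_j,p_{j+1}]$ cover the geodesic, and each of them lies within a uniformly bounded distance of $[x_j,x_{j+1}]$. The two endpoints of the latter lie in a single set $A(R)$, where $R$ is a region of the path.

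By Lemma~\ref{regions}(iii), it follows that $\cA$ is quasiconvex in $E_0$. Hence so is $W$. Thus $W$ is finitely generated and undistorted in $E_0$. It is then undistorted in the hyperbolic group $E$, which proves~(iii).
\end{proof}

\subsection{Conclusion of the proof}
By Proposition~\ref{criterion} and Lemma~\ref{wall}(iii), it remains to show that a subgroup of finite index of $W$ has codimension one in $E$.

Choose a point $o\in\alpha$ which lies on no line. We say that $g\in E$ \emph{lies in} a half-plane or a region $Y$ if $o\in g^{-1}Y$. This relation is $E$-equivariant, and for $g\in\Pi$ it means that $go\in Y$. A line \emph{separates} $g$ and $g'$ if they lie on different sides of it.

Only finitely many lines of a given level separate two given elements $g,g'$. Indeed, as $\lambda$ runs over the lines of that level, the $g^{-1}\lambda$ are the lifts of a closed geodesic. So all but finitely many of them cut off an arc of $\bS$ shorter than any prescribed length. By uniform continuity of $g'^{-1}g$, the same holds for the corresponding arcs cut off by the $g'^{-1}\lambda$. When both arcs are short, $o$ lies in neither of the two half-planes over them.

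For $h\in H$, let $\sigma_h(g,g')$ be the number modulo $2$ of lines of level $h$ which occur in $\cW$ and separate $g$ and $g'$. There is a function $f_h\co E\to\Z/2$, unique up to a constant, such that
\[
f_h(g)+f_h(g')=\sigma_h(g,g').
\]
For an edge $\epsilon=\{h,h'\}$ of the Cayley tree, let $\rho_\epsilon(g)$ be the number modulo $2$ of regions of $\cW$ over $\epsilon$ in which $g$ lies. This is defined by Lemma~\ref{regions}(ii).

An element of $E$ lies on the outer side of at most one boundary line of a region $R$, and of none exactly when it lies in $R$. So the number of boundary lines of $R$ separating $g$ and $g'$ is odd if and only if exactly one of $g,g'$ lies in $R$. By Lemmas~\ref{regions}(i) and~\ref{wall}(i), each line of level $h$ or $h'$ occurring in $\cW$ is a boundary line of exactly one region of $\cW$ over $\epsilon$. Summing over these regions, we obtain
\[
\rho_\epsilon(g)+\rho_\epsilon(g')=\sigma_h(g,g')+\sigma_{h'}(g,g').
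\]
Hence $f_h+f_{h'}+\rho_\epsilon$ is constant. Since the Cayley graph of $H$ is a tree, we can normalize the functions $f_h$ so that $f_h+f_{h'}=\rho_\epsilon$ for every edge. The family $(f_h)$ is then unique up to one global constant. Define
\[
F\co E\to\Z/2,\qquad F(g)=f_{q(g)}(g).
\]
By uniqueness, left translation by an element of $W$ changes $F$ by a constant. So $F$ is invariant under a subgroup $W'\leq W$ of index at most $2$. A set is $W'$-finite if and only if it is $W$-finite.

Generate $E$ by finitely many elements of $\Pi$ and by the $s_i$, and let $u$ be one of these generators. Then
\[
F(gu)+F(g)=\sigma_{q(gu)}(g,gu)+\rho_{\{q(g),q(gu)\}}(g),
\]
where the last term is omitted if $u\in\Pi$. Consider the sided lines of level $q(u)$ which separate $1$ and $u$, and the regions over $\{1,q(u)\}$ in which $1$ lies. They form a finite set of vertices of $\cG$. If $F(gu)\neq F(g)$, then $gv\in\cW$ for some $v$ in this set. Therefore $\{g\mid F(gu)\neq F(g)\}$ is $W$-finite.

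Finally, let $\lambda$ be a line of level $1$ which crosses $\alpha$. Then $A(\lambda)$ meets $B$. By Lemma~\ref{wall}(ii) and (N1), the only such line occurring in $\cW$ is $\ell$. Since $o\in\alpha$, it follows that
\[
F(b^m)+F(b^{-m})=\sigma_1(b^m,b^{-m})=1\qquad\mbox{for all large }m.
\]
On the other hand, $W$ is contained in $C\cup\bigcup_eCV_e$, and by (N1) the closure of this set does not contain $b^{\pm\infty}$. So the distance from $b^{\pm m}$ to $W$ tends to infinity. Both fibers of $F$ thus contain points arbitrarily far from $W$, and neither is $W$-finite. Hence $W'$ has codimension one, and Theorem~C follows.\qed

\section{Proof of Theorem~A}
\subsection{Closed surfaces}
Let $H$ be as in Theorem~C, with $k\geq2$, and put $E=E_H$. By \cite[Theorem~1.1]{MZ}, every subgroup of finite index of a virtually compact special hyperbolic group is conjugacy separable. Since $H$ is free, the sequence~\eqref{extension} splits, and $\wh E=\wh\Pi\rtimes\wh H$. As before, $c\in\Pi$ represents an essential simple closed curve, so that its centralizer in $E$ is $C=\langle c\rangle$.

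We first check that the centralizer of $c$ in $\wh E$ is the closure of $C$. Let $x\in\wh E$ centralize $c$, and let $E_1\leq E$ be a subgroup of finite index containing $C$. Write $x=yg$ with $y\in\wh E_1$ and $g\in E$. The element $gcg^{-1}=y^{-1}cy$ lies in $E\cap\wh E_1=E_1$, and it is conjugate to $c$ in $\wh E_1$. It is therefore conjugate to $c$ in $E_1$. Hence $g\in E_1C=E_1$ and $x\in\wh E_1$. The intersection of all the groups $\wh E_1$ is the closure of $C$, which proves the claim.

An element of the kernel of $\wh H\to\Out(\wh\Pi)$ has a lift to $\wh E$ which centralizes $\wh\Pi$. By the claim, this lift lies in $\wh\Pi$. So the kernel is trivial, which proves~(i).

For (ii), we use conjugacy separability of the extension, following Hagen and Sisto~\cite{HS}. The closure of $H$ in the congruence topology is the group $H'=\G(S)\cap\wh H$, where the intersection is taken in $\Out(\wh\Pi)$. Let $\gamma\in\Pi$ represent a filling curve, so that the stabilizer $\G_\gamma\leq\G(S)$ of its conjugacy class is finite.

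An automorphism $\varphi$ of $\Pi$ representing an element $f\in H'$ is induced by conjugation by an element of $\wh E$. So $\varphi(\gamma)$ and $\gamma$ are conjugate in $\wh E$, and hence in $E$. This means that $f\in H\,\G_\gamma$. Thus $H$ has finite index in $H'$.

The group $H'$ is torsion-free, because it is contained in the free profinite group $\wh H$. Being finitely generated and virtually free, it is free, say of rank $k'$. It is dense in $\wh H$, so it surjects onto $(\Z/2)^k$, and $k'\geq k$. Schreier's formula $k-1=[H':H](k'-1)$ now gives $H'=H$.

\subsection{Surfaces with punctures}\label{punctures}
Suppose now that $S$ has punctures. We pass to a closed branched cover, in the spirit of~\cite{Sym}. Choose a characteristic subgroup of finite index of $\pi_1(S)$ modulo which every simple loop around a puncture has order at least $4$. Let $G$ be the deck group of the corresponding cover, and let $\ol S$ be the closed surface obtained by filling in its punctures. By the Riemann--Hurwitz formula, $\ol S$ has genus at least $2$. Every mapping class of $S$ lifts, and the Birman--Hilden theorem (cf.\ \cite{MW} and \cite[Section~2.1]{Sym}) gives the exact sequence
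\[
1\to G\to N_{\G(\ol S)}(G)\to\G(S)\to1.
\]
The elements of $N_{\G(\ol S)}(G)$ acting trivially on $H_1(\ol S,\Z/3)$ form a torsion-free subgroup. It therefore maps isomorphically onto a subgroup $\G^\circ\leq\G(S)$. Let $\iota\co\G^\circ\hookrightarrow\G(\ol S)$ be the inverse map.

Let $K$ be a characteristic subgroup of finite index of $\pi_1(\ol S)$. Its inverse image in the fundamental group of the punctured cover contains a characteristic subgroup $K'$ of finite index of $\pi_1(S)$. A mapping class of $S$ with trivial image in $\Out(\pi_1(S)/K')$ is represented by an automorphism acting trivially on $\pi_1(S)/K'$. The corresponding lift acts trivially on $\pi_1(\ol S)/K$. Taking for $K$ the kernel of $\pi_1(\ol S)\to H_1(\ol S,\Z/3)$, and then the smaller characteristic subgroups, we see that $\G^\circ$ is open and that $\iota$ is continuous for the congruence topologies.

After passing to powers, we may assume that the $\phi_i$ lie in $\G^\circ$. Every puncture of the cover is a ramification point, so the lifted invariant foliations have at least two prongs there. Hence the classes $\iota(\phi_i)$ are pseudo-Anosov on $\ol S$. They are independent because $\iota$ is injective.

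By the closed case, for suitable $N$ the group $\iota(H)$ is free of rank $k$, and all its subgroups of finite index are closed in the congruence topology of $\G(\ol S)$. Taking inverse images under $\iota$, we find that all subgroups of finite index of $H$ are closed in $\G^\circ$, and hence in $\G(S)$. A closed subgroup of finite index of $H$ is open in $H$. This proves both (i) and~(ii).\qed

\section{Proofs of the corollaries}
\begin{proof}[Proof of Corollary~B]
The first assertion is Theorem~A(i). By Theorem~A, a subset of $H$ which is closed in the profinite topology of $H$ is closed in the congruence topology of $\G(S)$. Products of finitely generated subgroups of a free group are closed in its profinite topology, by the theorem of Ribes and Zalesskii~\cite{RZ}. In particular, all subgroups of finite index of a finitely generated subgroup $H_1\leq H$ are closed in the congruence topology. They are therefore open in $H_1$.
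\end{proof}

\begin{proof}[Proof of Corollary~D]
We may assume that $r\geq2$. Let $Q\leq\Pi$ be a free subgroup of rank $r$. It is quasiconvex in $E_H$ by Theorem~\ref{known}(ii). Quasiconvex subgroups of a compact special hyperbolic group are virtual retracts (cf.\ \cite[Section~7]{HW}). So there are subgroups of finite index $E'\leq E_H$ and $Q'\leq Q\cap E'$ of $E_H$ and $Q$ respectively, and a retraction $E'\to Q'$. The rank of $Q'$ is at least $r$.

Let $S'\to S$ be the cover corresponding to $\Pi'=\Pi\cap E'$. The group $E'/\Pi'$ is isomorphic to the finite index subgroup $q(E')$ of $H$, and its outer action on $\Pi'$ lifts $q(E')$ to $\G(S')$. The restriction of the retraction to $\Pi'$ is surjective, so it embeds $H^1(Q',\Z)$ in $H^1(S',\Z)$. The classes in the image extend to $E'$, and they are therefore fixed by $E'/\Pi'$.
\end{proof}

\end{document}
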